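\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{R-equivalence and retract rationality for algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\A{\mathbf{A}}
\def\P{\mathbf{P}}
\def\F{\mathbf{F}}
\def\m{\mathfrak{m}}
\def\arrow{\rightarrow}
\def\imp{\Rightarrow}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

A connected linear algebraic group $G$ over a field $k$ need not be
a rational variety. The standard obstruction is the group
$G(F)/R$ of points modulo Manin's R-equivalence, where $F$ runs over the
extension fields of $k$. Call $G$ {\it universally R-trivial }if all
these groups are trivial. That holds whenever $G$ is
{\it retract rational }in Saltman's sense, meaning that a dense open
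subset of $G$ is a retract of an open subset of affine space.
We prove the converse: every universally R-trivial linear algebraic group,
over any field, is retract rational (Theorem \ref{equiv}).

For smooth proper varieties in characteristic zero, there are implications
\begin{multline*}
\text{stably rational}\imp\text{retract rational}\\
\imp\text{universally R-trivial}\imp\text{universally }CH_0\text{-trivial}.
\end{multline*}
The first and last cannot be reversed, even for rationally connected
complex varieties, by the recent preprints \cite{retract} and \cite{FL}.
Whether the middle one can be reversed is an open problem; compare
Asok--Morel \cite[section 2]{AM} and Kahn--Sujatha \cite[section 8]{KS}.
In the language of motivic homotopy theory, it asks whether
$\A^1$-connected implies retract rational. Our theorem solves the problem
for varieties birational to a linear algebraic group
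(Corollary \ref{aone}). We do not solve it for arbitrary varieties.

For tori, the theorem is due to Colliot-Th\'el\`ene--Sansuc and Saltman
\cite{CTS77, CTS87, Saltman}. Gille proved it for simply connected
absolutely almost simple groups which are isotropic
\cite[Th\'eor\`eme 5.9]{GilleKT}, and Gille and Stavrova extended both
cases to group schemes over semilocal rings \cite{GS}. Those proofs depend on
knowing generators for the subgroup $RG(F)$ of points R-equivalent to 1.
The generators come from quasi-trivial tori in one case and from unipotent
subgroups in the other, and no such description is available in general.
Retract rationality, R-equivalence and weak approximation for simply connected
semisimple groups are also the subject of the recent preprint \cite{sc}.
We use nothing from it, and we claim no priority for that class of groups.
Our argument treats all groups at once, whether or not they are isotropic,
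simply connected, or reductive.

The main step describes $RG(F)$ without assuming that $G$ is R-trivial.
By definition, a point of $RG(F)$ lies on a rational curve through 1
which is defined over $F$. We show that it is the image of an $F$-point
under a rational map from affine space to $G$ which is defined
{\it over $k$}, provided that $F/k$ is separable and $F$ is not algebraic over
a finite field (Theorem \ref{param}).

This has two more applications. Over any field of characteristic zero,
R-equivalence accounts exactly for the failure of weak approximation in
a connected linear algebraic group (Theorem \ref{approx}).
Also, for reductive groups $G$ and $H$ over an infinite field, $G$ is
a rational retract of $H\times\A^n$ for some $n$ if and only if the functor
$F\mapsto G(F)/R$ is a retract of the functor $F\mapsto H(F)/R$
(Theorem \ref{functor}).

The proof of Theorem \ref{param} merges the Galois conjugates
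of a rational curve into one curve. Koll\'ar does that on any separably
rationally connected variety by smoothing a comb \cite{Kollar}, but his
method needs a large base field, such as a local field. We have to work over
$k(x_1,\ldots,x_r)$. For a group, we can use the conjugate curves as gluing
data for a torsor on the projective line, and the merged curve is then
a section of that torsor. The two facts about torsors
that we need, gluing and rigidity, are familiar from work on the
Grothendieck--Serre conjecture by Colliot-Th\'el\`ene--Ojanguren,
Panin--Stavrova--Vavilov, and Fedorov--Panin \cite{CTO, PSV, FP}.

\tableofcontents

\section{Notation}
\label{notation}

Varieties over a field $k$ are assumed to be integral. A {\it linear algebraic
group }is a smooth affine group scheme of finite type over $k$. Torsors
are right torsors for the \'etale topology. Separable field extensions
need not be algebraic. For a variety $X$, we write $\eta_X\in X(k(X))$
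for the generic point.

Let $G$ be a linear algebraic group over $k$, and $A$ a local $k$-algebra.
A {\it path }in $G$ over $A$ is an element $g\in G(A[u,1/p])$ with $g(0)=1$,
where $p\in A[u]$ is a polynomial such that $p(0)=1$ and $p(1)$ is a unit.
For a field $F/k$, the endpoints $g(1)$ of the paths over $F$ form a normal
subgroup $RG(F)$ of $G(F)$. Its cosets are the R-equivalence classes
\cite[section II.1]{Gille97}, and so $G(F)/R=G(F)/RG(F)$.
If $W$ is an open subset of affine space and $\varphi\colon W\arrow G$ is
a morphism, then
\begin{equation}
\label{line}
\varphi(a)\varphi(b)^{-1}\in RG(F)\quad\text{for all }a,b\in W(F),
\end{equation}
as one sees by restricting $\varphi$ to the line through $a$ and $b$.

A variety $X$ is a {\it rational retract }of a variety $Y$ if there are
dense open subsets $U\subset X$ and $V\subset Y$ and morphisms
$U\arrow V\arrow U$ whose composition is the identity. It is equivalent
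to ask for a morphism $\pi$ from a dense open subset $V$ of $Y$ to $X$
and a point $y\in V(k(X))$ with $\pi(y)=\eta_X$. Indeed, $y$ spreads out to
a section of $\pi$ over some dense open set $U$, and we can replace $V$
by $\pi^{-1}(U)$. Thus $X$ is retract rational if and only if it is
a rational retract of an affine space.

\section{Retract rationality}

In this section we show that retract rationality of a group can be tested
on the R-equivalence class of one point, the generic point. The proof
uses Theorem \ref{param}, which is proved independently in section
\ref{lifting}.

\begin{theorem}
\label{equiv}
For a connected linear algebraic group $G$ over a field $k$, the following
conditions are equivalent.

(1) $G(F)/R=1$ for every field $F/k$.

(2) The generic point $\eta_G$ is R-equivalent in $G(k(G))$ to a point
of $G(k)$.

(3) $G$ is retract rational over $k$.

(4) For every local $k$-algebra $A$ with infinite residue field $K$,
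the map $G(A)\arrow G(K)$ is surjective.

(5) For every field $F/k$ and every finite set $S$ of inequivalent
nontrivial absolute values on $F$, the group $G(F)$ is dense in
$\prod_{v\in S}G(F_v)$.
\end{theorem}

The point of the theorem is that (2) implies (3). The other implications are
standard (the criterion by lifting goes back to Saltman \cite{Saltman}),
and we include their short proofs.

Any formula for $G(F)/R$ now becomes a criterion for retract rationality.
For example, let $q$ be a nondegenerate quadratic form of even dimension over
a field $k$ of characteristic not 2. Merkurjev showed that $PGO^+(q)(F)/R$
is the group of similarity factors of $q_F$, modulo squares and norms from
finite extensions of $F$ that make $q$ hyperbolic
\cite[Theorem 1]{Merkurjev}. So $PGO^+(q)$ is retract rational if and only if,
over every field $F/k$, every similarity factor is a product of such elements.
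As another consequence, results proved for retract rational groups apply
to all universally R-trivial groups. One example is Krashen's extension
\cite{Krashen} of the local-global principle of
Harbater--Hartmann--Krashen \cite{HHK}.

\begin{corollary}
\label{aone}
Let $X$ be a smooth proper variety over a field $k$ of characteristic zero
which is birational to a connected linear algebraic group. Then $X$ is
$\A^1$-connected if and only if it is retract rational.
\end{corollary}

\begin{proof}
(Corollary \ref{aone})
By Asok and Morel, $X$ is $\A^1$-connected if and only if $X(F)/R$ is
a single point for every finitely generated field $F/k$
\cite[Corollary 2.4.4]{AM}. In characteristic zero, the set $X(F)/R$ is
a birational invariant of smooth proper varieties
\cite[Proposition 10]{CTS77}. A connected linear algebraic group over $k$
is isomorphic as a variety to $L\times \A^n$ with $L$ reductive, and hence
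is birational to $L\times (G_m)^n$. So we can assume that $X$ is a smooth
compactification of a reductive group $G$. In that situation, Gille proved that
$G(F)/R\arrow X(F)/R$ is bijective for all fields $F/k$ \cite{Gille04}.
Now apply Theorem \ref{equiv}.
\end{proof}

\begin{proof}
(Theorem \ref{equiv})
We can assume that $G$ has positive dimension $r$. Clearly (1) implies (2).
Assume (2), and write $\eta_G=\gamma\gamma_0$ with $\gamma\in RG(k(G))$ and
$\gamma_0\in G(k)$. The field $k(G)$ is separable over $k$, because $G$ is
smooth, and it is not algebraic over a finite field. By Theorem \ref{param},
there are an open subset $W$ of an affine space over $k$, a $k$-morphism
$\varphi\colon W\arrow G$, and a point $a\in W(k(G))$ with
$\varphi(a)=\gamma$. The $k$-morphism $\varphi\cdot\gamma_0$ sends $a$
to $\eta_G$. This proves (3).

Next assume (3). We have a dense open subset $U$ of $G$, an open subset $W$
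of affine space, and a morphism $\pi\colon W\arrow U$ with a section.
Define $\psi\colon W\times W\arrow G$ by $\psi(a,b)=\pi(a)\pi(b)^{-1}$.
Let $F$ be an infinite field over $k$. Then $U(F)=\pi(W(F))$ is Zariski dense
in $G_F$, and so $U\cap \gamma U$ has an $F$-point for each $\gamma\in G(F)$.
It follows that $\psi$ is surjective on $F$-points. Open subsets of
affine space have the lifting property in (4), and they have the density
property in (5) by the approximation theorem for absolute values.
So $G$ satisfies (4) and (5). Also, $G(F)/R=1$ for $F$ infinite,
by (\ref{line}).

To finish the proof of (1), we recall that $G(F)/R=1$ for every connected
linear algebraic group over a finite field $F$. By Lang's theorem and
the Bruhat decomposition, $G(F)$ is generated by the $F$-points of
a torus $T$ and of some smooth connected unipotent subgroups.
The latter are affine spaces. The torus $T$ is the quotient of
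a quasi-trivial torus $T'$ by a subtorus, and $T'(F)\arrow T(F)$ is surjective
by Lang's theorem. Since $T'$ is open in an affine space, (\ref{line})
applies again.

It remains to show that each of (4) and (5) implies (3). Write $k(G)$ as
a finite separable extension of $k'=k(x_1,\ldots,x_r)$, say
$k(G)=k'[y]/(f)$. The discrete valuation ring $A=k'[y]_{(f)}$ is the local
ring of $\A^{r+1}_k$ at a point with residue field $k(G)$. So (3) follows if
$\eta_G$ lifts to $G(A)$. That is immediate under (4). Under (5), let $F$ be the
fraction field of $A$, with its valuation $v$. By smoothness, the lifts of
$\eta_G$ to the completion $\widehat{A}$ form a nonempty open subset of
$G(F_v)$. That set contains a point of $G(F)$, and
$G(F)\cap G(\widehat{A})=G(A)$ because $G$ is affine.
\end{proof}

\section{Lifting rational curves}
\label{lifting}

We now prove that the R-trivial points of a group over an extension field
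come from rational parametrizations defined over the base field.

\begin{theorem}
\label{param}
Let $G$ be a linear algebraic group over a field $k$. Let $F$ be a separable
extension of $k$ which is not algebraic over a finite field, and let
$\gamma\in RG(F)$. Then there are an open subset $W$ of an affine space over
$k$, a $k$-morphism $\varphi\colon W\arrow G$, and a point $a\in W(F)$ such
that $\varphi(a)=\gamma$. If $k$ is infinite, we can also arrange that
$\varphi(b)=1$ for some $b\in W(k)$.
\end{theorem}

For $k$ infinite, this property characterizes the elements of $RG(F)$,
by (\ref{line}).

Separability cannot be omitted. For an odd prime $l$ and $k=\F_l(s)$,
Rosenlicht's group $y^l-y=sx^l$ has only finitely many $k$-points
\cite{Rosenlicht}. So every rational map over $k$ from affine space to this
group is constant. But over $k(s^{1/l})$ it becomes the additive group.

Theorem \ref{param} will follow from the next lemma. Note that the local ring
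is not assumed to be henselian.

\begin{lemma}
\label{lift}
Let $G$ be a linear algebraic group over a field $k$. Let $A$ be a noetherian
local $k$-algebra whose residue field $K$ is infinite and is a finite separable
extension of $k$. For every path $g$ in $G$ over $K$, there is a path
in $G$ over $A$ whose reduction is equal to $g$ in $G(K(u))$.
\end{lemma}

\begin{proof}
(Theorem \ref{param})
Choose a path $g$ over $F$ with $g(1)=\gamma$. It is defined over a subfield
$K$ of $F$ which is finitely generated over $k$, and we can take $K$ to be
infinite. Since $K/k$ is separable, $K$ is a finite separable extension
$k'[y]/(f)$ of a rational function field $k'=k(x_1,\ldots,x_r)$, $r\geq 0$.
The ring $A=k'[y]_{(f)}$ is the local ring of $\A^{r+1}_k$ at a point $\xi$
with residue field $K$. Apply Lemma \ref{lift} over the base field $k'$.
We get a path $\widetilde{g}\in G(A[u,1/P])$ that lifts $g$.

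There is an affine open neighborhood $B$ of $\xi$ in $\A^{r+1}_k$ over which
$P$ and $\widetilde{g}$ are defined. Let $W$ be the open subset $P\neq 0$ of
$B\times \A^1$. Then $\widetilde{g}$ is a $k$-morphism
$\varphi\colon W\arrow G$. The $K$-point $a=(\xi,1)$ lies in $W$, since
$P(1)$ is a unit in $A$, and $\varphi(a)=g(1)=\gamma$. Finally, $W$ contains
$B\times 0$, where $\varphi$ is identically 1. If $k$ is infinite, then
$B\times 0$ has a $k$-point.
\end{proof}

Before proving Lemma \ref{lift}, we recall the two facts on torsors
mentioned in the introduction. For the first, compare
\cite[section 2]{CTO}, and for the second, compare \cite{PSV, FP}.
We give proofs, since we do not assume that $G$ is reductive.
In both lemmas, $G$ is a linear algebraic group over $k$, and $A$ is
a noetherian local $k$-algebra with any residue field $K$.

\begin{lemma}
\label{glue}
Let $D\subset \A^1_A$ be a closed subscheme which is finite over $A$, and let
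$U=\P^1_A-D$. Let $V\arrow \P^1_A$ be a separated \'etale morphism such that
the inverse image $D'$ of $D$ maps isomorphically to $D$. For every
$w\in G(V-D')$, there is a $G$-torsor $E$ over $\P^1_A$ with a section
$\sigma$ over $U$ and a section $\tau$ over $V$ such that $\tau=\sigma w$
on $V-D'$.
\end{lemma}

\begin{proof}
We define a cocycle for the \'etale covering of $X=\P^1_A$ by $U$ and $V$.
On $U\times_X V=V-D'$, use $w$. The diagonal is open and closed in
$V\times_X V$, and its complement lies over $U$, because $D'\cong D$.
Use the element 1 on the diagonal and $(pr_1^*w)^{-1}(pr_2^*w)$ on its
complement. The cocycle condition clearly holds over $U$. Since $D$ is
contained in the zero scheme of a monic polynomial, $U$ is schematically dense
in $X$, and that remains true after \'etale base change. As $G$ is separated,
the cocycle condition holds everywhere. The torsor $E$ exists by descent
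for affine schemes.
\end{proof}

\begin{lemma}
\label{rigid}
Let $E$ be a $G$-torsor over $\P^1_A$ whose restriction to $\P^1_K$ is trivial.
Then every section of $E$ over $\infty\in\P^1(A)$ extends to a unique section
over $\P^1_A$.
\end{lemma}

\begin{proof}
Embed $G$ as a closed subgroup of $GL(n)$ over $k$, and let $N$ be the vector
bundle associated to $E$. The bundle $N_K$ is trivial, and so
$H^1(\P^1_K,N_K)=0$. By cohomology and base change, a basis of sections of
$N_K$ lifts to sections of $N$. The resulting map $O^n\arrow N$ is
an isomorphism along the closed fiber. Since $A$ is local and $\P^1_A$ is
proper over $A$, the only open subset of $\P^1_A$ containing the closed fiber
is the whole space. So $N$ is trivial.

A trivialization of $N$ gives a $G$-equivariant morphism $E\arrow GL(n)$.
Thus $E$ is the pullback of the $G$-torsor $GL(n)\arrow GL(n)/G$ by a morphism
$s\colon \P^1_A\arrow GL(n)/G$. Since $E$ has a section over $\P^1_K$,
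the restriction of $s$ to $\P^1_K$ factors through the affine scheme $GL(n)$.
So $s$ maps $\P^1_K$ to one point. The inverse image of an affine open
neighborhood of that point contains the closed fiber, and hence is all of
$\P^1_A$. Therefore $s$ factors through $\Spec H^0(\P^1_A,O)=\Spec A$.

We have shown that $E$ is pulled back from a $G$-torsor $E_0$ over $A$.
A section of $E$ is then an $A$-morphism $\P^1_A\arrow E_0$. Since $E_0$
is affine, such morphisms correspond bijectively to elements of $E_0(A)$,
by evaluation at $\infty$.
\end{proof}

The idea for Lemma \ref{lift} is as follows. The path $g$ makes sense over
the finite \'etale $A$-algebra $A\otimes_k K$, which has one closed point
that we want and others that we do not want. We reparametrize $g$ so that it
shrinks to the constant path at the unwanted points. For $G$ commutative,
we could finish by taking the norm down to $A$. In general, Lemmas \ref{glue} and
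\ref{rigid} provide a substitute for the norm.

\begin{proof}
(Lemma \ref{lift})
Write $g\in G(K[u,1/p])$, where $p(u)=\sum_{j=0}^m p_ju^j$ has $p_0=1$ and
$p(1)\neq 0$. Define a monic polynomial
$$q_1(t)=t^{m+1}p(1/t)\in K[t].$$
Then $g(1/t)$ is a morphism to $G$ from the complement of the zero set of $q_1$
in $\P^1_K$, with value 1 at $t=\infty$.

Let $\m$ be the maximal ideal of $A$, and let $A'=A\otimes_k K$. This is
a finite \'etale $A$-algebra, and we view it as a $K$-algebra by the second
factor. We have
$$A'/\m A'=K\otimes_k K=K\times K'',$$
where the first projection is multiplication and $K''$ is a finite \'etale
$K$-algebra. Choose $\epsilon\in A'$ which reduces to $(1,0)$.

Let $\theta$ be a generator of the field $K$ over $k$, and let
$\theta=\theta_1,\theta_2,\ldots,\theta_d$ be its conjugates in
an algebraic closure $\overline{K}$. Since $K$ is infinite, there is
an element $\lambda\in K^*$ such that the elements
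$c_i=\lambda(\theta_i-\theta)$ satisfy
\begin{equation}
\label{general}
q_1(c_i)\neq 0\quad\text{and}\quad c_i\neq 1\quad\text{for }2\leq i\leq d.
\end{equation}
Choose $c\in A'$ which reduces to $\lambda\otimes\theta-\lambda\theta\otimes 1$.
Its image in the first factor $K$ is 0. Its image in $K''$ takes the distinct
values $c_2,\ldots,c_d$ at the $\overline{K}$-points of $\Spec K''$, where
$K''$ is viewed as an algebra over $A/\m=K$.

Define
$$q(t)=\sum_{j=0}^m p_j\epsilon^j(t-c)^{m+1-j}\in A'[t].$$
This polynomial is monic and divisible by $t-c$, and it is equal to
$(t-c)^{m+1}p(\epsilon/(t-c))$. So $t-c$ and $p(\epsilon/(t-c))$ are both
units in $A'[t,1/q]$, and we can define
$$w=g\bigg(\frac{\epsilon}{t-c}\bigg)\in G(A'[t,1/q]).$$
Over the factor $K$ of $A'/\m A'$, we have $q=q_1$ and $w=g(1/t)$.
Over the factor $K''$, we have $q=(t-c)^{m+1}$ and $w=g(0)=1$.

Let $D'\subset \A^1_{A'}$ be the zero scheme of $q$. It is finite over $A$.
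We claim that the projection $\pi\colon \A^1_{A'}\arrow \A^1_A$ restricts to
a closed embedding of $D'$. That is, $A[t]\arrow A'[t]/(q)$ should be
surjective. The target is a finitely generated $A$-module, and so, by
Nakayama's lemma, we can check this after tensoring over $A$ with
$\overline{K}$. The map becomes
$$\overline{K}[t]\arrow \overline{K}[t]/(q_1)\times
\prod_{i=2}^d \overline{K}[t]/((t-c_i)^{m+1}).$$
It is surjective by the Chinese remainder theorem, since the $c_i$ are
distinct and are not roots of $q_1$. That proves the claim.

Let $D\cong D'$ be the image of $D'$ in $\A^1_A$. Its closed fiber is
a disjoint union $D_1\amalg D_2$, where $D_1$ is the zero scheme of $q_1$ and
$D_2$ has geometric points $c_2,\ldots,c_d$. The finite \'etale morphism
$\pi^{-1}(D)\arrow D$ has the section $D'$, and so
$\pi^{-1}(D)=D'\amalg D''$ for a closed subscheme $D''$. Let
$V=\A^1_{A'}-D''$ and $U=\P^1_A-D$. By Lemma \ref{glue}, there is a $G$-torsor
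$E$ over $\P^1_A$ with sections $\sigma$ over $U$ and $\tau$ over $V$ such that
$\tau=\sigma w$ on $V-D'$.

We now show that $E$ is trivial over $\P^1_K$. Consider the section
$$\rho_0=\sigma\cdot g(1/t)$$
over $U_K=\P^1_K-(D_1\amalg D_2)$. Since $E$ is affine over $\P^1_A$, we can
check that $\rho_0$ extends across a closed point of $\P^1_K$ by passing to
an \'etale neighborhood of that point. The closed fiber of $V$ is
$V_1\amalg V_2$, with $V_1$ open in $\A^1_K$ and $V_2$ open in $\A^1_{K''}$,
and $V_i$ is an \'etale neighborhood of $D_i$. On $V_1$ we have $w=g(1/t)$,
and so $\rho_0=\tau$. Thus $\rho_0$ extends across $D_1$. On $V_2$ we have
$w=1$, and so $\rho_0$ is $\tau$ times the pullback of $g(1/t)$. The map
$g(1/t)$ is regular along $D_2$, because $D_2$ is disjoint from $D_1$.
Thus $\rho_0$ also extends across $D_2$. So $\rho_0$ is a section of $E$
over all of $\P^1_K$, and it agrees with $\sigma$ at $\infty$.

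By Lemma \ref{rigid}, $E$ has a section $\rho$ over $\P^1_A$ which agrees
with $\sigma$ at $\infty$. Its restriction to $\P^1_K$ is $\rho_0$, by
the uniqueness in that lemma applied over $K$. Write $\rho=\sigma h$ on $U$,
with $h\in G(U)$. Then $h(\infty)=1$, and $h$ reduces to $g(1/t)$ on $U_K$.

Finally, let $Q\in A[t]$ be the norm of $q$. It is a monic polynomial with
the same zero set as $D$. The point $t=1$ of $\P^1_K$ is not in $D_1$, since
$q_1(1)=p(1)\neq 0$, and it is not in $D_2$, by (\ref{general}). So $Q(1)$ is
a unit in $A$. Therefore $P(u)=u^{\deg Q}Q(1/u)$ has $P(0)=1$ and $P(1)$
a unit. The element $h(1/u)\in G(A[u,1/P])$ is a path over $A$ that lifts $g$.
\end{proof}

\section{Weak approximation}

Colliot-Th\'el\`ene and Sansuc related weak approximation for tori to
R-equivalence \cite{CTS77}. For other groups, especially over number fields,
see Sansuc \cite{Sansuc}, Th\u{a}\'ng \cite{Thang}, and Gille \cite{Gille97}.
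Theorem \ref{param} gives such a relation for every group, with no
arithmetic hypothesis on the field. The completion of $k$ at an absolute value
$v$ is written $k_v$.

\begin{theorem}
\label{approx}
Let $G$ be a linear algebraic group over a field $k$. Let $S$ be a finite set
of inequivalent nontrivial absolute values on $k$ such that each $k_v$ is
separable over $k$. Then the closure of $RG(k)$ in $\prod_{v\in S}G(k_v)$
contains $\prod_{v\in S}RG(k_v)$.

Suppose in addition that $G$ is connected and $k$ has characteristic zero.
Then the closure of $G(k)$ is $G(k)\cdot \prod_{v\in S}RG(k_v)$. In particular,
$G(k)$ is dense in $\prod_{v\in S}G(k_v)$ if and only if
$$G(k)/R\arrow \prod_{v\in S}G(k_v)/R$$
is surjective.
\end{theorem}

\begin{proof}
We can assume that $S$ is nonempty. Then $k$ is not algebraic over a finite
field. Let $v\in S$ and $\gamma\in RG(k_v)$. Theorem \ref{param} gives
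$\varphi\colon W\arrow G$ over $k$, with $\varphi(a)=\gamma$ and $\varphi(b)=1$
for some $a\in W(k_v)$ and $b\in W(k)$. Since $W$ is open in affine space,
there is a sequence of points $a_j\in W(k)$ that converges to $a$ at $v$
and to $b$ at the other elements of $S$. The points $\varphi(a_j)$ lie in
$RG(k)$, by (\ref{line}). They converge to $\gamma$ at $v$ and to 1 at the
other elements of $S$. The closure of $RG(k)$ is a subgroup, and so
the first statement follows.

In characteristic zero, a connected linear algebraic group is unirational
\cite[Theorem 18.2]{Borel}. By generic smoothness, there is a smooth morphism
to $G$ from a nonempty open subset of affine space. By the implicit function
theorem and (\ref{line}), $RG(k_v)$ is open in $G(k_v)$. So
$G(k)\cdot\prod_{v\in S}RG(k_v)$ is an open subgroup of the product, and hence
it is closed. It contains $G(k)$, and it lies in the closure of $G(k)$
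by the first statement.
\end{proof}

\section{The functor of R-equivalence classes}

Theorem \ref{equiv} compares a group with a point. In this section we compare
two reductive groups (understood to be connected). Write $G/R$ for the functor
$F\mapsto G(F)/R$ from the category of extension fields of $k$
to the category of sets.

\begin{theorem}
\label{functor}
Let $G$ and $H$ be reductive groups over an infinite field $k$. Then $G$ is
a rational retract of $H\times \A^n$ for some $n$ if and only if there are
natural transformations $\alpha\colon G/R\arrow H/R$ and
$\beta\colon H/R\arrow G/R$ such that $\beta\alpha$ is the identity.
\end{theorem}

The maps $\alpha$ and $\beta$ are not required to be homomorphisms. In
particular, if the functors $G/R$ and $H/R$ are isomorphic, then each group is
a rational retract of the product of the other with an affine space.

\begin{proof}
Reductive groups are unirational over any field \cite[Theorem 18.2]{Borel}.
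By (\ref{line}), it follows that $RG(F)$ is Zariski dense in $G_F$ for every
field $F/k$. So every R-equivalence class meets any given dense open subset $U$
of $G$. Two points of $U(F)$ in the same class are joined by a single rational
curve in $G$, which restricts to a rational curve in $U$. Thus $U(F)/R=G(F)/R$.
The same goes for dense open subsets of the group $H\times \A^n$, which
has the same R-equivalence classes as $H$. So a rational retraction gives
a retraction of functors.

Conversely, suppose that $\alpha$ and $\beta$ are given. Let $K=k(G)$, and
choose $h\in H(K)$ in the class $\alpha[\eta_G]$. Choose a point of $G(k(H))$
in the class $\beta[\eta_H]$, and view it as a morphism $f\colon H_0\arrow G$
on a dense open subset $H_0$ of $H$. Also, choose a dominant morphism
$\psi\colon Z\arrow H$ with $Z$ open in an affine space. After translating
$\psi$, we can assume that it sends some $k$-point to 1.

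Let $L$ be the function field of $Z_K$, and let $y=h\cdot\psi(\eta_Z)\in H(L)$.
By (\ref{line}), $y$ is R-equivalent to $h$. Also, $y$ lies over the generic
point of $H$, and so it is the image of $\eta_H$ under an embedding of fields
$k(H)\arrow L$. By naturality, we have
$$[f(y)]=\beta[y]=\beta[h]=[\eta_G]$$
in $G(L)/R$. The field $L$ is separable over $k$. By Theorem \ref{param},
there are an open subset $W$ of some $\A^n_k$, a $k$-morphism
$\varphi\colon W\arrow G$, and a point $a\in W(L)$ such that
$f(y)\varphi(a)=\eta_G$.

So the generic fiber of the morphism $f\cdot\varphi\colon H_0\times W\arrow G$
has an $L$-point. That fiber is a scheme of finite type over the infinite field
$K$, and $L$ is purely transcendental over $K$. Therefore the fiber has
a $K$-point. By section \ref{notation}, $G$ is a rational retract
of $H\times\A^n$.
\end{proof}

\end{document}
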